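\documentclass[12pt]{article}
\usepackage{mathtools,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist{topsep=0.5ex,itemsep=0ex,leftmargin=3em}
\setlist[enumerate]{label=\textnormal{(\alph*)}}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\swapnumbers
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{thing}[thm]{}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
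\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ex}{ex}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\Z}{\mathbf Z}
\newcommand{\F}{\mathbf F}
\newcommand{\bH}{\mathbf H}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\cJ}{\mathcal J}
\newcommand{\ol}{\overline}
\newcommand{\ceq}{\coloneqq}
\let\phi\varphi
\let\epsilon\varepsilon

\title{\large\textbf{Hearing higher rank in nonpositive curvature}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $N$ be a closed real-analytic Riemannian manifold of nonpositive sectional curvature.
We prove that the spectrum of the Laplacian on functions determines whether $N$ has rank one or higher rank.
The invariant which decides is the constant term in the expected length of the closed geodesic homotopic to a long Brownian loop.
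Together with the Galois theory of maximal tori and Pila's counting theorem, this yields a global rigidity statement: if $N$ is isospectral to any irreducible locally symmetric manifold of noncompact type and rank at least two, then $N$ is locally isometric to it.
\end{abstract}

\section{Introduction}

Our conventions are collected in \S\ref{subsec:notation}.

\subsection{Spectral background}

\begin{thing}
Let $N$ be a closed manifold of nonpositive curvature.
Its \emph{rank} is the least dimension of the space of parallel Jacobi fields along a complete geodesic.
The rank rigidity theorem of Ballmann and Burns--Spatzier \cite{Ba85,BS} divides such manifolds into two classes.
Those of rank one include all negatively curved manifolds and share much of their dynamics.
For those of \emph{higher rank}, i.e.\ rank at least two, the universal cover is a Riemannian product or a symmetric space.
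By Ballmann--Eberlein \cite{BE}, the fundamental group tells the two classes apart.
\end{thing}

\begin{question}\label{q:rank}
Does the Laplace spectrum tell the two classes apart?
\end{question}

\noindent
The singularities of the wave trace occur at lengths of closed geodesics \cite{DG}, and a closed flat produces a stronger singularity than a hyperbolic closed geodesic does.
This does not answer Question \ref{q:rank}.
A manifold of rank one may contain closed flats, and nothing obviously prevents their singularities from covering those of the hyperbolic geodesics.

Closely related is the problem of whether local symmetry can be heard.
Heat invariants detect constant curvature in dimension at most five \cite{Ta}.
On the other hand, local symmetry is inaudible for manifolds with boundary \cite{GS}, and several weakenings of it are inaudible for closed manifolds \cite{AS}.
In negative curvature there are rigidity theorems for deformations \cite{CS} and for metrics near a given one \cite{Sh}; see \cite{DDMO,Hu} for recent analogues concerning the length spectrum.
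In higher rank, Prasad--Rapinchuk \cite{PR09} (assuming Schanuel's conjecture), Yeung \cite{Ye}, and Pujahari--Satpathy \cite{PS} compare the spectra of two manifolds which are \emph{both} assumed to be locally symmetric.
This leaves the following question.

\begin{question}\label{q:sym}
Is a nonpositively curved manifold which is isospectral to an irreducible locally symmetric manifold of higher rank itself locally symmetric?
\end{question}

\noindent
We show that the answer to both questions is ``yes'' for real-analytic metrics.

\subsection{First main result}

\begin{defn}\label{defn:mass}
Write $N=\Gamma\backslash X$, where $X$ is the universal cover.
Let $p_t$ be the heat kernel of $X$, let $D$ be a bounded fundamental domain, and let $\ell(\gamma)$ be the translation length of $\gamma\in\Gamma$.
Put
\[
\mu_t(\gamma)\ceq\int_Dp_t(x,\gamma x)\,dx,\qquad
h_L(t)\ceq\sum_{\ell(\gamma)=L}\mu_t(\gamma),\qquad
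m(t)\ceq\sum_LL\,h_L(t).
\]
Thus $h_L(t)$ is the mass of the Brownian loops of duration $t$ which are freely homotopic to a closed geodesic of length $L$.
Since $\sum_Lh_L(t)=\tr e^{-t\Delta}\to1$, we think of $m(t)$ as an expected length.
\end{defn}

\begin{mainthm}[Theorem \ref{thm:main} below]\label{thm:A}
Let $N$ be a closed manifold of nonpositive curvature.
\begin{enumerate}
\item
Assume that $X$ has no Euclidean factor.
Then $m(t)/t$ has a limit $\alpha$ as $t\to\infty$, and $N$ has rank one if and only if $m(t)-\alpha t\to0$.
\item
Assume that $N$ is real-analytic and isospectral to a closed real-analytic manifold $N'$ of nonpositive curvature.
Then $N$ has rank one if and only if $N'$ does.
\end{enumerate}
\end{mainthm}

\begin{rmk}\mbox{}
\begin{enumerate}
\item
Neither manifold is assumed to be locally symmetric, and there is no hypothesis on the multiplicities of lengths or on the nondegeneracy of closed geodesics.
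For example, among analytic manifolds of nonpositive curvature, one of rank one is never isospectral to one which is finitely covered by a Riemannian product.
\item
The following example shows the mechanism.
On a hyperbolic surface, Selberg's trace formula shows that $\ell$ is nearly Gaussian with mean $t$ and variance $2t$, and that $m(t)=t+o(1)$.
On a product of two such surfaces the length is $(\ell_1^2+\ell_2^2)^{1/2}$, and the fluctuations of $\ell_1-\ell_2$ give $m(t)=\sqrt2\,t+1/\sqrt2+o(1)$.
\item
Analyticity is used only in \S\ref{subsec:audible}, chiefly to recover the functions $h_L$ from the spectrum.
We do not know whether Theorem \ref{thm:A}(b) holds for smooth metrics, nor whether the exact value of the rank is always audible.
\item
On the proof:
In rank one, the length attached to a long loop is, up to an error tending to $0$, a sum of terms each depending on two consecutive pieces of the loop.
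A loop has no endpoints, so the expectation has no constant term.
The estimate is proved with Schottky sets, a device taken from \cite{AMS,BMSS,Go}.
For Brownian loops in homotopy classes on hyperbolic surfaces, see \cite{LJ,WX}.
\end{enumerate}
\end{rmk}

\subsection{Second main result and application to Einstein manifolds}

A closed locally symmetric manifold of noncompact type is \emph{irreducible} if none of its finite covers is a nontrivial Riemannian product.

\begin{mainthm}[Theorem \ref{thm:main-2} below]\label{thm:B}
Let $M$ be a closed irreducible locally symmetric manifold of noncompact type and rank at least two.
Let $N$ be a closed real-analytic manifold of nonpositive curvature which is isospectral to $M$.
Then $N$ is locally symmetric and irreducible, and the universal covers of $M$ and $N$ are isometric.
\end{mainthm}

\begin{rmk}\mbox{}
\begin{enumerate}
\item
The universal cover of $M$ may have any number of irreducible factors, belonging to real or complex simple groups, and each factor may be scaled arbitrarily.
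The theorem recovers the factors and their scales.
No relation between the fundamental groups of $M$ and $N$ is assumed.
\item
On the proof:
After Theorem \ref{thm:A}, the main point is to exclude that a finite cover of $N$ is a product.
A product would give many additive relations among the squared lengths of $M$, which are quadratic forms in logarithms of algebraic numbers.
Following the strategy of Pila--Zannier \cite{PZ}, we convert these into multiplicative relations among eigenvalues.
Those are impossible because the Galois group of a typical loop contains a Weyl group.
\end{enumerate}
\end{rmk}

\begin{cor}
Let $M$ be as in Theorem \ref{thm:B}.
A closed Einstein manifold of nonpositive curvature which is isospectral to $M$ is locally isometric to $M$, and has the same Euler characteristic, $L^2$-Betti numbers and simplicial volume.
\end{cor}

\begin{proof}
Einstein metrics are real-analytic \cite{DK}, so Theorem \ref{thm:B} applies.
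The spectrum determines the volume, and the listed invariants depend only on the volume and the universal cover.
\end{proof}

\subsection{Notation}\label{subsec:notation}

Geometry:
\begin{enumerate}
\item
Manifolds are connected, Riemannian and of positive dimension.
``Curvature'' means sectional curvature, and ``analytic'' refers to the manifold and its metric.
The spectrum is that of the Laplacian $\Delta\geq0$ on functions, with multiplicities.
\item
Brownian motion $B_t$ has transition operators $e^{-t\Delta}$.
The letters $c,C$ denote positive constants which may change from line to line.
\end{enumerate}
Arithmetic:
\begin{enumerate}[resume]
\item
We view $\ol\Q$ inside $\C$.
We write $\Gal_F$ for the absolute Galois group of a number field $F$, and $\sigma\in\Gal_\Q$ for complex conjugation.
``Height'' means absolute logarithmic Weil height.
\item
For a torus $T$, we write $\mathrm X^*(T)_\Q$ for its geometric character group tensored with $\Q$.
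\end{enumerate}

\subsection{Outline of the paper}

Section \ref{sec:bg} recalls the structure theory of nonpositively curved manifolds and shows that the $h_L$ are spectral invariants.
The basic estimate for long loops occupies \S\S\ref{subsec:schottky}--\ref{subsec:local}, and Theorem \ref{thm:A} is deduced in \S\ref{subsec:A}.
We study Galois groups of loops in \S\ref{subsec:generic}, count points on quadrics in \S\ref{subsec:count}, and obtain Theorem \ref{thm:B} in \S\ref{subsec:B}.

\section{Geometric background}\label{sec:bg}

Throughout \S\S\ref{sec:bg}--\ref{sec:A}, $N=\Gamma\backslash X$ is a closed manifold of nonpositive curvature.

\subsection{The factors of the universal cover}

\begin{thing}\label{thing:structure}
Write the de Rham decomposition as
\[
X=X_0\times Y\times X_1\times\dots\times X_k,
\]
where $X_0$ is Euclidean, $Y$ is symmetric of noncompact type, and $X_1,\dots,X_k$ are irreducible and not symmetric.
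We use the following theorems.
\begin{enumerate}
\item
The elements of $\Gamma$ with constant displacement function, called \emph{Clifford translations}, form a lattice of translations of $X_0$ \cite{Eb83}.
\item
For $i\geq1$, the factor $X_i$ has rank one \cite{Ba85,BS} and discrete isometry group \cite{Eb82}.
In particular $\rank N=\dim X_0+\rank Y+k$.
If $X_0$ is a point, then $\Gamma$ has a subgroup of finite index $\Gamma_Y\times\Gamma_1\times\dots\times\Gamma_k$, where $\Gamma_Y\subseteq\Isom(Y)^\circ$ and $\Gamma_i\subseteq\Isom(X_i)$ are cocompact lattices \cite{Eb82,BE}.
\end{enumerate}
\end{thing}

\begin{thing}\label{thing:rank-one}
Let $\ol X_i$ be the visual compactification of $X_i$.
By \cite{Ba82} and \cite[III.3]{Ba95}, the group $\Gamma_i$ contains a nonabelian free group, has only infinite orbits on $\partial X_i$, and contains an element $h$ with an axis $c$ such that:
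\begin{enumerate}
\item
for every $\epsilon>0$ there are neighborhoods $U^\pm$ of $c(\pm\infty)$ in $\ol X_i$ such that every geodesic from $U^-$ to $U^+$ passes within $\epsilon$ of $c(0)$;
\item
for all neighborhoods $U^\pm$ of $c(\pm\infty)$ and all large $n$, we have $h^{\pm n}(\ol X_i\smallsetminus U^\mp)\subseteq U^\pm$.
\end{enumerate}
We take $c(0)$ as base point of $X_i$.
Brownian motion on $X_i$ has a linear drift: $d(B_0,B_t)/t$ converges in $L^1$ to a constant $a_i$ \cite{Gu}.
The bottom of the spectrum of $X_i$ is positive \cite{Br81} and balls grow at most exponentially, so $a_i>0$.
\end{thing}

\begin{thing}\label{thing:symmetric}
Let $G\ceq\Isom(Y)^\circ$, with Lie algebra $\fg$, and let $r\ceq\rank Y$.
Fix a base point $o$, a Cartan subspace $\fa$ with the inner product given by the metric, and a closed Weyl chamber.
Let $\rho$ be the half-sum of the positive roots with multiplicities, viewed as a linear form or as a vector.
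Let $\kappa(x,y)$ be the chamber-valued distance.
It is $G$-invariant and $1$-Lipschitz in each variable, and $\langle\kappa,\rho\rangle$ is invariant under all of $\Isom(Y)$.
The Jordan projection of an isometry $g$ with an axis is $\lambda(g)\ceq\lim\kappa(o,g^no)/n$.
We need two facts.
\begin{enumerate}
\item
For $g_1,g_2,g_3\in G$, the vector $\sum_i\kappa(o,g_io)-\lambda(g_1g_2g_3)$ is a nonnegative combination of simple roots.
This is the submultiplicativity of norms in representations whose highest weights are multiples of the fundamental weights.
\item
For $t\geq1$, the law of $\kappa(B_0,B_t)$ has density at most $Ct^{-r/2}e^{-|z-2t\rho|^2/5t}$ at $z\in\fa$.
Indeed, the heat kernel estimate of Anker--Ostellari \cite{AO}, multiplied by the radial volume density, is at most $Ct^{-r/2}(1+|z|/t)^{(\dim Y-r)/2}e^{-|z-2t\rho|^2/4t}$.
\end{enumerate}
\end{thing}

\subsection{Brownian loops}

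\begin{thing}\label{thing:heat}
Let $Z(t)\ceq\tr e^{-t\Delta}$.
Let $\PP_t\ceq\mu_t/Z(t)$, a probability measure on $\Gamma$, and let $\EE_t$ be its expectation.
Fix $o\in X$.
\begin{enumerate}
\item
Let $\widehat N\to N$ be a finite cover, with first nonzero eigenvalue $\gap(\widehat N)$.
For $t\geq1$ its heat kernel is $\vol(\widehat N)^{-1}+O(e^{-\gap(\widehat N)(t-1)})$.
The implied constant depends only on $N$, because the heat kernel of $\widehat N$ at time $1$ is at most that of $N$.
So if the cover is Galois with group $Q$, each fiber of $\Gamma\to Q$ has $\mu_t$-mass $1/\#Q+O(e^{-\gap(\widehat N)(t-1)})$.
\item
By the Gaussian upper bound and the Harnack inequality of \cite{LY}, for $x,x'\in D$, $\tau\in[1,2]$ and $t\geq1$ we have
\[
\sum_\gamma p_\tau(x,\gamma x')\,d(o,\gamma o)^2\leq C,
\qquad
p_t(x,\gamma x')\leq C\int_{\gamma D}p_{t+1}(o,y)\,dy.
\]
\item
Let $\widehat\Gamma\subseteq\Gamma$ have finite index, and let $f\geq0$ be a class function on $\Gamma$.
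Taking a union of translates of $D$ as fundamental domain, we see that the integral of $f$ for the measure $\mu_t$ of $\widehat\Gamma\backslash X$ is at most $[\Gamma:\widehat\Gamma]$ times its integral for that of $N$.
\end{enumerate}
\end{thing}

\begin{lem}\label{lem:tv}
For integers $s\geq1$ and $t\geq2$, we have $\sum_\gamma|\mu_t(\gamma)-\mu_{t+s}(\gamma)|\leq Cs/\sqrt t$.
\end{lem}

\begin{proof}
Since $\sum_\gamma p_1(y,\gamma x)$ is bounded, it suffices, by the semigroup property, to show that $\|p_t(x,\cdot)-p_{t+s}(x,\cdot)\|_{L^1}\leq Cs/\sqrt t$ for all $x$ and all integers $t\geq1$.
We use the classical Mineka coupling.
Run Brownian motion in stages whose durations are independent and uniform in $\{1,2\}$.
The kernels $p_1,p_2$ are bounded below on $\gamma D\times\gamma D$.
So with a fixed positive probability, a stage starting in $\gamma D$ can be realized by choosing the endpoint uniformly in $\gamma D$, independently of the duration.

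Give two copies of the motion the same endpoints at every stage.
Give them independent durations at the stages just described, and equal durations otherwise.
The difference of their clocks is a lazy simple random walk.
It reaches $s$ within $t/2$ stages except with probability $O(s/\sqrt t)$.
From then on let the copies follow the same path, so that $B_t=B'_{t+s}$.
\end{proof}

\subsection{Spectral invariants of analytic manifolds}\label{subsec:audible}

\begin{prop}\label{prop:audible}
Two isospectral closed analytic manifolds of nonpositive curvature have the same function $h_L$ for every $L\geq0$.
\end{prop}

\begin{proof}
Let $K(\tau,x,y)$ be the kernel of $\cos(\tau\sqrt\Delta)$ on $X$, which is supported in $\{d(x,y)\leq|\tau|\}$.
Let $\Gamma_\gamma$ be the centralizer of $\gamma$.
Since $\Gamma$ is cocompact, $d(x,\gamma x)$ is a proper function on $\Gamma_\gamma\backslash X$.
Hence
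\[
w_\gamma(\tau)\ceq\int_{\Gamma_\gamma\backslash X}K(\tau,x,\gamma x)\,dx
\]
is a distribution, supported in $\{|\tau|\geq\ell(\gamma)\}$.
Let $w_L$ be the sum of the $w_\gamma$ over the finitely many conjugacy classes of length $L$.
Then $\tr\cos(\tau\sqrt\Delta)=\sum_Lw_L(\tau)$, a locally finite sum.

We claim that $w_\gamma$ is real-analytic on $\{|\tau|>\ell(\gamma)\}$; this is the analytic form of the Poisson relation.
By propagation of analytic singularities \cite{Sj}, the analytic wave front set of $K$ consists of covectors $(\tau,\omega;x,\xi;y,-\eta)$ such that $|\omega|=|\xi|\neq0$ and the geodesic flow carries $(y,\eta)$ to $(x,\xi)$ in time $\pm\tau$.
Apply the rules for pullback and proper pushforward \cite[\S8.5]{Ho}.
They show that $w_\gamma$ is analytic near $\tau$ unless $\gamma$ translates some geodesic by $|\tau|$.
In nonpositive curvature, this forces $|\tau|=\ell(\gamma)$.

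Let $w'_L$ be the distributions of the second manifold, and suppose that $L$ is minimal with $w_L\neq w_L'$.
The wave traces agree and the sets of lengths are closed and discrete, so $w_L-w'_L$ vanishes on $\{|\tau|<L+\delta\}$ for some $\delta>0$.
By the claim it vanishes everywhere, a contradiction.

Finally, $h_L(t)=(4\pi t)^{-1/2}\int e^{-\tau^2/4t}w_L(\tau)\,d\tau$ in the following sense.
Cut the Gaussian into smooth even pieces, the $n$th supported in $\{n-1\leq|\tau|\leq n+1\}$.
For fixed $t$, the $n$th piece gives a kernel on $X$ of size $O(e^{-cn^2})$, supported in $\{d\leq n+1\}$ \cite{CGT}.
As $\Gamma$ grows at most exponentially, the sum over $n$ and $\gamma$ converges absolutely.
\end{proof}

\begin{lem}\label{lem:euclid}
If $N$ is analytic, then its spectrum determines $\dim X_0$.
\end{lem}

\begin{proof}
The spectrum determines $n=\dim N$ and $\vol N$.
We have $p_t(x,y)\leq(4\pi t)^{-n/2}e^{-d(x,y)^2/4t}$ by \cite{DGM}.
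If $\gamma$ is not a Clifford translation, the analytic function $d(x,\gamma x)^2$ exceeds $\ell(\gamma)^2$ almost everywhere.
By dominated convergence and the product formula for heat kernels,
\[
\lim_{t\to0}(4\pi t)^{n/2}e^{L^2/4t}h_L(t)=\vol(N)\cdot\#\{\text{Clifford translations in $\Gamma$ of length $L$}\}.
\]
By (\ref{thing:structure}.a), the number of Clifford translations of length at most $L$ grows like $L^{\dim X_0}$.
\end{proof}

\section{Theorem \ref{thm:A}}\label{sec:A}

In \S\S\ref{subsec:schottky}--\ref{subsec:local} we assume that $X_0$ is a point.

\subsection{Schottky sets}\label{subsec:schottky}

\begin{thing}
Let $d_i$ be the distance in the factor $X_i$.
Define vectors in $\fa\times\R^k$ by
\[
V(x,y)\ceq(\kappa(x,y),d_1(x,y),\dots,d_k(x,y)),\qquad
a\ceq(2\rho,a_1,\dots,a_k),
\]
and put $\alpha\ceq|a|$ and $u\ceq a/\alpha$.
Then $|V|=d$, and $V(B_0,B_t)/t\to a$ in $L^1$.
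For $\gamma\in\Gamma$ let $v(\gamma)\ceq\lim V(o,\gamma^no)/n$.
This equals $V(x,\gamma x)$ for $x$ on an axis, so $|v(\gamma)|=\ell(\gamma)$.

Put $\phi\ceq\langle V,u\rangle$.
Isometric factors have the same drift, so $\phi$ is $\Gamma$-invariant.
It is a positive combination of the $d_i$ and $\langle\kappa,2\rho\rangle$, and it satisfies the triangle inequality (see \eqref{eq:norm} below).
In rank one, $\phi=d$.
\end{thing}

\begin{thing}\label{thing:rep}
Suppose that $Y$ is not a point.
Let $\fn\subseteq\fg$ be the sum of the positive root spaces.
Let $R$ be the subrepresentation of $\bigwedge^{\dim\fn}\fg$ generated by a unit vector $\omega$ of the line $\bigwedge^{\dim\fn}\fn$.
It is an absolutely irreducible representation of $G$ with highest restricted weight $2\rho$, and it is stable under $\Isom(Y)$.
For the standard inner product, the stabilizer of $o$ acts orthogonally and $\fa$ acts symmetrically.
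Hence
\begin{equation}\label{eq:norm}
\langle\kappa(o,go),2\rho\rangle=\log\|R(g)\|\qquad(g\in\Isom(Y)).
\end{equation}
The lattice $\Gamma_Y$ is Zariski-dense in $G$, and contains an element $h$ whose Jordan projection is regular.
Choose $o$ on its axis, and the chamber containing the direction of that axis.
If $\Pi$ is the orthogonal projection onto $\R\omega$, then $R(h^n)/\|R(h^n)\|=\pm\Pi+o(1)$.
From now on, $o\in X$ has these base points and those of (\ref{thing:rank-one}) as its components.
\end{thing}

\begin{lem}\label{lem:schottky}
For all $\epsilon,\theta>0$ there are subsets $C^\pm\subseteq X$ and nonempty finite sets $S^\pm\subseteq\Gamma$ with the following properties.
\begin{enumerate}
\item
For each $y\in X$ and each sign, the proportion of $f\in S^\pm$ with $fy\notin C^\pm$ is at most $\theta$.
\item
Let $q_1,\dots,q_n\in\Gamma$, put $y_j\ceq q_jo$, and let $y_0,y_{n+1}\in X$.
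If $y_{j\pm1}\in q_jC^\pm$ for $1\leq j\leq n$, then
\[
0\leq\sum_{j=0}^n\phi(y_j,y_{j+1})-\phi(y_0,y_{n+1})\leq n\epsilon.
\]
\end{enumerate}
\end{lem}

\begin{proof}
We construct the sets in each factor and take their products, with $S^\pm\subseteq\Gamma_Y\times\Gamma_1\times\dots\times\Gamma_k$.
It suffices to check (a) and (b) in each factor.
The $q_j$ may permute the $X_i$; this is harmless, since we use the same constants $\eta,\delta$ for all of them.

\emph{The factors $X_i$.}
Let
\[
C^\pm(\eta)\ceq\{y: d(o,y)>1/\eta,\ \angle_o(y,c(\pm\infty))<\eta\}.
\]
By (\ref{thing:rank-one}.a), we may fix $\eta\leq\pi/4$ so that geodesics from $C^-(\eta)$ to $C^+(\eta)$ pass within $\epsilon/2$ of $o$.
We claim that for some $\delta<\eta$,
\begin{equation}\label{eq:shadow}
y\in C^+(\delta)\ \text{ and }\ \angle_y(o,z)\geq\pi/2\quad\Longrightarrow\quad z\in C^+(\eta).
\end{equation}
Otherwise there are $y_n\to c(+\infty)$ and $z_n\notin C^+(\eta)$ with $\angle_{y_n}(o,z_n)\geq\pi/2$.
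By convexity, the distance to $z_n$ is nonincreasing along $[o,y_n]$, and $d(o,z_n)\geq d(o,y_n)$.
So a subsequence of $z_n$ tends to a point $\xi\neq c(+\infty)$ of $\partial X_i$ whose Busemann function is nonincreasing along $c([0,\infty))$.
This means that $\angle_{c(s)}(c(+\infty),\xi)\leq\pi/2$ for $s\geq0$.
Hence $\angle_o(c(+\infty),h^{-n}\xi)\leq\pi/2$ for all $n\geq0$.
But $h^{-n}\xi\to c(-\infty)$ by (\ref{thing:rank-one}.b), and the claim follows.

Take $C^\pm\ceq C^\pm(\delta)$.
In the situation of (b), we show by descending induction that $y_{n+1}\in q_jC^+(\eta)$ for all $j$.
For $j=n$ this is given.
If it holds for $j+1$, then $\angle_{y_{j+1}}(y_j,y_{n+1})\geq\pi-2\eta\geq\pi/2$, and \eqref{eq:shadow} gives it for $j$.
Consequently $[y_{j-1},y_{n+1}]$ passes within $\epsilon/2$ of $y_j$, so
\[
d(y_{j-1},y_{n+1})\geq d(y_{j-1},y_j)+d(y_j,y_{n+1})-\epsilon.
\]
Summing over $j$ gives (b).

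For (a), choose $g_1,\dots,g_J\in\Gamma_i$, with $J\geq1/\theta$, such that the points $g_j^{-1}c(-\infty)$ are distinct.
Choose a neighborhood $U$ of $c(-\infty)$ such that the sets $g_j^{-1}U$ are disjoint.
Each $y$ satisfies $g_jy\in U$ for at most one $j$.
By (\ref{thing:rank-one}.b), the set $S^+\ceq\{h^ng_j\}_j$ works for large $n$.
The set $S^-$ is built in the same way.

\emph{The factor $Y$.}
For $\delta\leq1/6$, and with $g$ ranging over $\Isom(Y)$, put
\begin{align*}
C^+&\ceq\{go:\|(1-\Pi)R(g)\|\leq\delta\|R(g)\|\},\\
C^-&\ceq\{go:\|R(g^{-1})(1-\Pi)\|\leq\delta\|R(g^{-1})\|\}.
\end{align*}
These conditions depend only on the point $go$.
In (b), write $y_0=q_0o$ and $y_{n+1}=q_{n+1}o$ with $q_0,q_{n+1}\in G$, and let $A_j$ be $R(q_j^{-1}q_{j+1})$ divided by its norm.
Then $\|(1-\Pi)A_j\|\leq\delta$ for $j\geq1$.
Also $\|A_j(1-\Pi)\|\leq\delta$, and hence $|A_j\omega|\geq1-\delta$, for $j\leq n-1$.
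If $|(1-\Pi)w|\leq2\delta|w|$ and $j\leq n-1$, then
\[
|A_jw|\geq\big((1-\delta)(1-2\delta)-2\delta^2\big)|w|=(1-3\delta)|w|.
\]
If moreover $j\geq1$, then $|(1-\Pi)A_jw|\leq\delta|w|\leq2\delta|A_jw|$.
Starting from a vector at which $A_n$ attains its norm, we get $\|A_0\cdots A_n\|\geq(1-3\delta)^n$.
By \eqref{eq:norm}, this is (b) once $\delta$ is small.

For (a), let $J\geq\dim(R)/\theta$.
By Zariski density and irreducibility, there are $g_1,\dots,g_J\in\Gamma_Y$ such that any $\dim R$ of the linear forms $\langle\omega,R(g_j)\,\cdot\,\rangle$ are independent.
So there is $c>0$ such that each matrix $A$ satisfies $\|\Pi R(g_j)A\|\geq c\|A\|$ for all but at most $\dim R$ indices $j$.
By (\ref{thing:rep}), the set $S^+\ceq\{h^ng_j\}_j$ works for large $n$.
For $S^-$, put the vectors $R(g_j)^{-1}\omega$ in general position and take $\{h^{-n}g_j\}_j$.
\end{proof}

\subsection{The length of a long loop}\label{subsec:local}

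Define a probability measure $\nu_t$ on $\Gamma$ and a number $\Phi(t)$ by
\[
\nu_t(\gamma)\ceq\frac1{\vol N}\int_D\int_Dp_t(x,\gamma x')\,dx\,dx',
\qquad
\Phi(t)\ceq\sum_\gamma\nu_t(\gamma)\phi(o,\gamma o).
\]
Under $\nu_t$ we have $V(o,\gamma o)/t\to a$ in $L^1$.
In particular $\Phi(t)/t\to\alpha$.
The next proposition is the heart of the paper.

\begin{prop}\label{prop:local}
Fix an integer $b\geq3$.
As $s\to\infty$,
\[
\EE_{bs}\langle v(\gamma),u\rangle=b\big(\Phi(2s)-\Phi(s)\big)+o(1).
\]
\end{prop}

\begin{proof}
Let $J\ceq\lfloor s\rfloor$ and $\tau\ceq s/J\in[1,2]$.
Choose $(x_j,g_j)\in D\times\Gamma$, for $j\in\Z/bJ\Z$, at random with density
\[
Z(bs)^{-1}\prod_jp_\tau(x_{j-1},g_jx_j).
\]
Then $\gamma\ceq g_1\cdots g_{bJ}$ has law $\PP_{bs}$.
For $j\in\Z$, define $w_j\in\Gamma$ by $w_0=1$ and $w_j=w_{j-1}g_j$, so that $w_{j+bJ}=\gamma w_j$.
Put $z_i\ceq w_{iJ}o$, and call $\{j:(i-1)J<j\leq iJ\}$ the $i$th \emph{block}.

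Fix $\epsilon>0$.
We will show that, with probability $1-O(e^{-cs})$,
\begin{equation}\label{eq:local}
\Big|\langle v(\gamma),u\rangle-\sum_{i=1}^b\big(\phi(z_{i-1},z_{i+1})-\phi(z_{i-1},z_i)\big)\Big|\leq4b\epsilon.
\end{equation}
Let us first see that this suffices.
By (\ref{thing:heat}.b), every term in \eqref{eq:local} has second moment $O(s^2)$, so the exceptional event contributes $o(1)$ to the expectation.
By cyclic symmetry, the product of the $g_j$ over two consecutive blocks equals a given $g\in\Gamma$ with probability
\[
Z(bs)^{-1}\int_D\int_Dp_{2s}(x,gx')\,p^N_{(b-2)s}(x',x)\,dx\,dx'=(1+O(e^{-cs}))\,\nu_{2s}(g).
\]
Here $p^N$ is the heat kernel of $N$, and we used $b\geq3$ and (\ref{thing:heat}.a).
Likewise the product over one block has law $(1+O(e^{-cs}))\nu_s$.
Taking expectations in \eqref{eq:local} and letting $\epsilon\to0$ proves the proposition.

Apply Lemma \ref{lem:schottky} with $\theta=1/(10b)$.
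Given all the $x_j$, the $g_j$ are independent, and each takes every value in the finite set $(S^-)^{-1}S^+$ with probability at least some $c_0>0$.
We may therefore generate them as follows.
Each $j\in\Z/bJ\Z$ is \emph{marked} independently with probability $c_0$.
If $j$ is marked, we draw $f_j^\pm\in S^\pm$ uniformly and independently, and put $g_j=(f_j^-)^{-1}f_j^+$.
Otherwise we draw $g_j$ from the complementary law.
With probability $1-O(e^{-cs})$, every block has at least $c_0J/2$ marked indices.
For marked $j\in\Z$, put
\[
q_j\ceq w_{j-1}(f_j^-)^{-1}=w_j(f_j^+)^{-1}.
\]

Condition on the $x_j$, the marks, the unmarked $g_j$ and the $f_j^-$.
Call $y$ a \emph{forward target} of block $i$ if $y=z_i$, or if $y=q_{j'}o$ for a marked $j'$ in block $i+1$.
For marked $j$ in block $i$, we have $q_j^{-1}y=f_j^+w_j^{-1}y$.
The point $w_j^{-1}y$ depends only on the steps after $j$ in blocks $i$ and $i+1$, whose indices are distinct modulo $bJ$.
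Reveal the $f_j^+$ in decreasing order of $j$.
By Lemma \ref{lem:schottky}(a), each event $y\notin q_jC^+$ then has conditional probability at most $\theta$.
Chernoff's bound and a union bound over the targets give the following, with probability $1-O(e^{-cs})$: for each forward target $y$ of each block, $y\in q_jC^+$ for all but a proportion $2\theta$ of the marked $j$ in that block.
By symmetry, the same holds with $C^-$ for the \emph{backward targets}, namely $z_{i-1}$ and the points $q_{j'}o$ of block $i-1$.

Suppose that all these events occur.
Choose a marked index $j(i)$ in each of the blocks $1,\dots,b$, uniformly and independently, and extend the choice periodically.
Put $y_i\ceq q_{j(i)}o$, so that $y_{i+b}=\gamma y_i$.
The requirements
\[
z_{i-1},\,y_{i-1}\in q_{j(i)}C^-,\qquad z_i,\,y_{i+1}\in q_{j(i)}C^+
\]
amount to $4b$ conditions, each failing with probability at most $2\theta$.
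As $8b\theta<1$, some choice satisfies them all.
Lemma \ref{lem:schottky}(b) now gives
\begin{align*}
\phi(z_{i-1},z_i)&\approx\phi(z_{i-1},y_i)+\phi(y_i,z_i),\\
\phi(z_{i-1},z_{i+1})&\approx\phi(z_{i-1},y_i)+\phi(y_i,y_{i+1})+\phi(y_{i+1},z_{i+1}),\\
\langle v(\gamma),u\rangle=\lim_n\frac{\phi(y_1,\gamma^ny_1)}n&\approx\sum_{i=1}^b\phi(y_i,y_{i+1}),
\end{align*}
with errors at most $\epsilon$, $2\epsilon$ and $b\epsilon$, respectively.
Subtract the first line from the second and sum over $i$.
The terms $\phi(y_i,z_i)$ cancel by periodicity, and we obtain \eqref{eq:local}.
\end{proof}

\begin{cor}\label{cor:linear}
As $t\to\infty$:
\begin{enumerate}
\item
$\EE_t\langle v(\gamma),u\rangle=\alpha t+o(1)$ and $\Phi(2t)-\Phi(t)=\alpha t+o(1)$;
\item
$\EE_t\ell(\gamma)/t\to\alpha$, and $v(\gamma)/t\to a$ in $\PP_t$-probability.
\end{enumerate}
\end{cor}

\begin{proof}
Let $F(t)\ceq\EE_t\langle v(\gamma),u\rangle$.
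Proposition \ref{prop:local} with $b=3$ and $b=6$ gives $F(t)/t\to\alpha$ and $2F(t)-F(2t)\to0$.
Therefore
\[
F(t)-\alpha t=\sum_{j\geq0}2^{-j-1}\big(2F(2^jt)-F(2^{j+1}t)\big)\longrightarrow0,
\]
and (a) follows.
For (b), take $b=3$ in the preceding proof.
We have $\langle v(\gamma),u\rangle\leq\ell(\gamma)\leq\sum_{i=1}^3d(z_{i-1},z_i)$.
After division by $t$, the last term tends to $\alpha$ in $L^1$, and the expectation of the first tends to $\alpha$.
So all three tend to $\alpha$ in $L^1$.
Since $|v(\gamma)|=\ell(\gamma)$, this gives (b).
\end{proof}

\subsection{Statement and proof}\label{subsec:A}

\begin{thm}\label{thm:main}
Let $N$ be a closed manifold of nonpositive curvature.
\begin{enumerate}
\item
If $X_0$ is a point, then $m(t)/t\to\alpha$ and $\liminf(m(t)-\alpha t)\geq0$.
Moreover $m(t)-\alpha t\to0$ if and only if $N$ has rank one.
\item
If $N$ is analytic and isospectral to a closed analytic manifold $N'$ of nonpositive curvature, then $N$ has rank one if and only if $N'$ does.
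\end{enumerate}
\end{thm}

\noindent
\emph{Proof.}
Part (b) follows from (a).
Indeed, $N$ and $N'$ have the same dimension, and so do their Euclidean factors by Lemma \ref{lem:euclid}.
If these factors are nontrivial, rank one is equivalent to dimension one.
If they are trivial, apply (a) and Proposition \ref{prop:audible}.

For (a), consider the class function $\ex(\gamma)\ceq\ell(\gamma)-\langle v(\gamma),u\rangle\geq0$.
Since $Z(t)=1+O(e^{-ct})$, Corollary \ref{cor:linear} gives $m(t)/t\to\alpha$ and
\[
m(t)-\alpha t=\EE_t\ex(\gamma)+o(1).
\]
In rank one, $\ex=0$.
So assume that $N$ has higher rank and that $\EE_t\ex(\gamma)\to0$.
We reach a contradiction in each of two cases.

\begin{proof}[Case 1: $X=Y$]
Here $r\geq2$ and $v=\lambda$.
Write $z^\perp$ for the component of $z\in\fa$ orthogonal to $u$.
Since $|\lambda(\gamma)^\perp|^2\leq2\ell(\gamma)\ex(\gamma)$, we have $\lambda(\gamma)^\perp/\sqrt t\to0$ in probability.

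Take $t=3s$ with $s=2^j$, and write $\gamma=\gamma_1\gamma_2\gamma_3$ according to the three blocks in the proof of Proposition \ref{prop:local}.
The joint law of the $\gamma_i$ is
\[
Z(t)^{-1}\int_{D^3}\prod_{i\in\Z/3\Z}p_s(x_{i-1},\gamma_ix_i)\,dx_1\,dx_2\,dx_3.
\]
By (\ref{thing:heat}.a), the event $\mathcal E$ that all three $\gamma_i$ lie in $G$ has probability tending to $[\Gamma:\Gamma\cap G]^{-3}$.

Put $\delta\ceq\sum_i\kappa(o,\gamma_io)-\lambda(\gamma)$.
Then $\langle\delta,u\rangle$ is nonnegative and has expectation $3\Phi(s)-3\alpha s+o(1)$.
Summing the second formula of Corollary \ref{cor:linear}(a) over powers of $2$ shows that this expectation is $o(j)$.
On $\mathcal E$ we have $|\delta|\leq C\langle\delta,u\rangle$ by (\ref{thing:symmetric}.a), because each simple root has positive inner product with $\rho$.
Hence, for each $\eta>0$, the event
\[
\Big|\sum_i\kappa(o,\gamma_io)^\perp\Big|\leq\eta\sqrt s
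\]
has probability at least $[\Gamma:\Gamma\cap G]^{-3}-o(1)$.

On the other hand, by (\ref{thing:heat}.b), the joint law of the $\gamma_i$ is at most $C$ times that of three independent elements with law $\gamma\mapsto\int_{\gamma D}p_{s+1}(o,y)\,dy$.
Fix two of these and apply (\ref{thing:symmetric}.b) to the third.
For large $s$, the displayed event has probability at most $C\eta^{r-1}$, with $C$ independent of $\eta$.
This is a contradiction for small $\eta$.
\end{proof}

\begin{proof}[Case 2: $k\geq1$]
By (\ref{thing:structure}.b), a finite cover of $N$ is a product $N_1\times N_2$, where $N_1=\Gamma_1\backslash X_1$ and $\dim N_2>0$.
By (\ref{thing:heat}.c), the expectation of $\ex$ tends to $0$ on this cover too, and we work there.
The lengths $\ell_1,\ell_2$ in the two factors are independent.
Let $u_1,u_2>0$ be the norms of the corresponding components of $u$.
Then $\langle v,u\rangle\leq u_1\ell_1+u_2\ell_2$, so
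\[
(u_2\ell_1-u_1\ell_2)^2=\ell^2-(u_1\ell_1+u_2\ell_2)^2\leq2\ell\cdot\ex.
\]
By the Cauchy--Schwarz inequality, $\EE_t|u_2\ell_1-u_1\ell_2|=o(\sqrt t)$.
Averaging over $\ell_2$ shows that $\ell_1$ is within $o(\sqrt t)$ of a constant in $L^1$.
Corollary \ref{cor:linear}(a), applied to $N_1$, gives $\EE_t\ell_1=a_1t+o(1)$.
Thus $(\ell_1-a_1t)/\sqrt t\to0$ in probability.

Fix $\eta>0$, and let $t\to\infty$ through the integers.
As $a_1>0$, the laws of $\ell_1$ at the times $t$ and $t+\lfloor\eta\sqrt t\rfloor$ are asymptotically singular.
For small $\eta$, this contradicts Lemma \ref{lem:tv} for $N_1$.
\end{proof}

\section{Theorem \ref{thm:B}}

In \S\S\ref{subsec:generic}--\ref{subsec:count}, $M=\Gamma\backslash Y$ is a closed irreducible locally symmetric manifold of noncompact type and rank $r\geq2$, and $\PP_t$ refers to $M$.

\subsection{Galois groups of loops}\label{subsec:generic}

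\begin{thing}\label{thing:arith}
By Margulis's arithmeticity theorem \cite[Chapter IX]{Ma}, there is a $\Q$-simple Lie algebra $\fh$, with adjoint group $\bH$, such that $\fh_\R$ is the sum of $\fg$ and a compact algebra and $\Gamma$ is commensurable with the projection of $\bH(\Z)$.
Let $\Lambda$ be a normal subgroup of finite index in $\Gamma$ contained in that projection.
The image of $\fh$ in $\fg$ consists of those $x$ for which $\ad x$ lies in the $\Q$-span of $\Ad\Lambda$, so it is stable under $\Gamma$.
Thus $\Gamma$ embeds in $\Aut(\fh)$ and preserves a lattice in $\fh$.

Put $\Gamma^0\ceq\Gamma\cap\bH$.
By a \emph{component} we mean a coset of $\bH$ in $\Aut(\fh)$ which meets $\Gamma$.
By Borel's density theorem, $\Gamma$ meets each component in a Zariski-dense set.
Let $\bH(\F_p)^+$ be the image of the $\F_p$-points of the simply connected cover; its index in $\bH(\F_p)$ is bounded.
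For sufficiently large primes, we have the following.
\begin{enumerate}
\item
The image of $\Gamma^0$ modulo a product of distinct primes $p_i$ contains $\prod_i\bH(\F_{p_i})^+$, by strong approximation \cite{No}.
\item
The Cayley graphs of $\Gamma$ modulo $p$ are expanders \cite[Theorem 1]{SV}.
Hence the corresponding covers $M_p$ satisfy $\gap(M_p)\geq c$ \cite{Br86}.
\end{enumerate}
\end{thing}

\begin{lem}\label{lem:escape}
There is $\beta>0$ with the following property.
For each $n$ there is $C$ such that, if $\mathcal C$ is a component and $f$ is a complex polynomial of degree at most $n$ in the matrix entries which is not identically zero on $\mathcal C$, then
\[
\PP_t\big(\gamma\in\mathcal C,\ f(\gamma)=0\big)\leq Ce^{-\beta t}\qquad(t\geq1).
\]
\end{lem}

\begin{proof}
Expanding the coefficients in a $\Q$-basis of $\C$, we may assume that $f$ is rational.
The restrictions to $\mathcal C$ of the integral polynomials of degree at most $n$ form a lattice, and we scale $f$ to be primitive in it.
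Evaluation at finitely many points of $\Gamma\cap\mathcal C$ is injective on this lattice, hence also on its reduction modulo every large $p$.
So $f$ is nonzero on $\mathcal C$ modulo every $p$ larger than a bound depending only on $n$.

Let $h\ceq\dim\bH$.
Then $f$ has $O(p^{h-1})$ zeros in $\mathcal C(\F_p)$, while the image of $\Gamma$ modulo $p$ has at least $cp^h$ elements.
By (\ref{thing:heat}.a) and (\ref{thing:arith}.b), the probability in question is $O(p^{-1}+p^{h-1}e^{-c_1t})$, where $c_1>0$ does not depend on $n$.
Choose $p$ of size $e^{c_1t/h}$.
\end{proof}

\begin{thing}\label{thing:regular}
Fix a finite Galois extension $F|\Q$ splitting $\bH$, and a pinning over $F$ with torus $T$ and Weyl group $W$.
Each component has the form $\bH\theta$, where $\theta$ is a pinned automorphism.
Let $\nu$ be the exponent of $\Aut(\fh)/\bH$.
We use the following facts \cite{St}.
The conjugates of $T\theta$ are dense in $\bH\theta$.
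The centralizer $W^\theta$ is the Weyl group of $(\bH^\theta)^\circ$.
As a representation of $W^\theta$, the space $\mathrm X^*(T)_\Q^\theta$ is a sum of pairwise nonisomorphic irreducibles, one for each $\theta$-orbit of simple factors of $\bH_{\ol\Q}$.

Call $g\in\bH\theta$ \emph{regular} if $g^\nu$ is regular semisimple, with maximal torus $T_g$, and $g$ normalizes a Borel subgroup containing $T_g$.
A general element of $T\theta$ is regular, because $T^\theta$ contains the image of the sum of the positive coroots.
So the regular elements contain a dense open subset of $\bH\theta$.

A regular $g$ can be conjugated into $T\theta$ in such a way that $T_g$ goes to $T$, and two such conjugations differ on $T$ by an element of $W^\theta$.
If $g$ is defined over $F$, it follows that $\Gal_F$ acts on $\mathrm X^*(T_g)$ through a homomorphism
\[
\psi_g\colon\Gal_F\to W^\theta,
\]
well defined up to conjugacy.
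In the same way, a regular element over a residue field of $F$ has a \emph{type}: the conjugacy class of Frobenius in $W^\theta$.
We call $\gamma\in\Gamma$ \emph{generic} if it is regular and $\psi_\gamma$ is surjective.
\end{thing}

\noindent
For $\theta=1$, this description of tori is as in \cite[\S3]{LP} and \cite[\S2]{HZ}.
The next proof prescribes unramified tori at several split primes and applies Jordan's lemma, as in \cite{PR03} and \cite[\S3.2]{HZ}.
The analogous statements for random walks are in \cite{JKZ,LR}.

\begin{lem}\label{lem:generic}
The $\PP_t$-probability that $\gamma$ is generic tends to $1$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:escape}, $\gamma$ is regular with probability tending to $1$.
Fix a component $\bH\theta$ and an element $w\in W^\theta$.
Let $p$ be a large prime which splits completely in $F$, and fix a prime of $F$ above it.
Lang's theorem in $(\bH^\theta)^\circ$ gives a $\theta$-fixed $x$ such that $T_w\ceq xTx^{-1}$ is a torus over $\F_p$ with Frobenius $w$.
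For all but a proportion $O(1/p)$ of $y\in T_w(\F_p)$, the element $y\theta$ is regular, with torus $T_w$ and type $[w]$.

The group $T_w(\F_p)$ surjects onto $\bH(\F_p)/\bH(\F_p)^+$.
Hence $T_w$ has at least $\#\bH(\F_p)/(\#W\cdot\#T_w(\F_p))$ conjugates under $\bH(\F_p)^+$.
Such conjugation preserves each coset of $\bH(\F_p)^+$ in $\bH(\F_p)\theta$, and a regular element determines its torus.
So in every one of these cosets, the regular elements of type $[w]$ have proportion at least $1/(2\#W)$.

If $\gamma$ reduces to such an element, then $T_\gamma$ is unramified at $p$, and $\psi_\gamma$ sends Frobenius into $[w]$.
Use $j$ such primes.
By (\ref{thing:heat}.a) and (\ref{thing:arith}.a), the probability that $\gamma\in\bH\theta$ is regular and the image of $\psi_\gamma$ misses $[w]$ has limit superior at most $(1-1/(2\#W))^j$.
Let $j\to\infty$.
By Jordan's lemma, a subgroup of $W^\theta$ meeting every conjugacy class is all of $W^\theta$.
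\end{proof}

\begin{thing}\label{thing:omega}
For $\gamma\in\Gamma$, let $\Omega(\gamma)\subseteq\ol\Q^\times\otimes\Q$ be the span of the eigenvalues of $\gamma$ on $\fh$.
It is a $\Gal_\Q$-module.
Let $\fa_\Q^*$ be the $\Q$-span of the restricted roots; this defines a rational structure on $\fa$.
The absolute values of the eigenvalues of $\gamma$ are $1$ and the numbers $e^{\chi(\lambda(\gamma))}$, where $\chi$ is a restricted root.
Since $|z|^2=z\cdot\sigma(z)$, the space
\[
A(\gamma)\ceq\{e^{\chi(\lambda(\gamma))}:\chi\in\fa^*_\Q\}
\]
is contained in $\Omega(\gamma)$.
Moreover, as $\gamma$ is an integral matrix, for each restricted root $\chi$ the number $e^{\chi(\lambda(\gamma))}$ has bounded degree and height $O(\ell(\gamma))$.
\end{thing}

\begin{lem}\label{lem:irreducible}
Let $\gamma$ be generic, and put $\mathrm X_\gamma\ceq\mathrm X^*(T_\gamma)_\Q$.
Then $\chi\mapsto\chi(\gamma^\nu)\otimes\frac1\nu$ is an isomorphism of $\Gal_\Q$-modules from the $\gamma$-invariants of $\mathrm X_\gamma$ onto $\Omega(\gamma)$, and these modules are irreducible.
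In particular $\dim\Omega(\gamma)\leq\dim T$, with equality if and only if $\gamma\in\Gamma^0$.
\end{lem}

\begin{proof}
The map $\mathrm X_\gamma\to\Omega(\gamma)$ is surjective, Galois-equivariant and $\gamma$-invariant, so it remains surjective on the $\gamma$-invariants.
By (\ref{thing:regular}), these form a sum of pairwise nonisomorphic irreducible $\Gal_F$-modules, indexed by the $\gamma$-orbits of simple factors.
As $\fh$ is $\Q$-simple, $\Gal_\Q$ permutes the summands transitively, so the sum is irreducible.
Finally $\Omega(\gamma)\neq0$, because $\gamma\neq1$ and hence $\ell(\gamma)>0$.
\end{proof}

\subsection{Logarithms of algebraic numbers on a quadric}\label{subsec:count}

We say that an affine subspace has \emph{rational direction} if it is a translate of a linear subspace defined over $\Q$.
Single points are allowed.

\begin{lem}\label{lem:count}
Let $q$ be a real quadratic form on $\R^n$, and let $d\geq1$ and $\epsilon>0$.
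There is $C$ such that the following holds for all $b\in\R$ and $H\geq1$.
The points $z\in\{q=b\}$ for which every $e^{z_i}$ is algebraic of degree at most $d$ and height at most $H$ lie in at most $Ce^{\epsilon H}$ affine subspaces, each of rational direction and contained in $\{q=b\}$.
\end{lem}

\begin{proof}
The sets $\{x\in\R_{>0}^n:q(\log x)=b\}$ form a family definable in the o-minimal structure $\R_{\exp}$.
Apply Pila's refinement \cite[Theorem 3.6]{Pi} of the Pila--Wilkie theorem \cite{PW}.
It says that the points $(e^{z_i})_i$ lie in $O(e^{\epsilon H})$ \emph{blocks} contained in this set, uniformly in $b$.
Each block is a connected manifold contained in a semialgebraic manifold of the same dimension, and the latter belongs to one of finitely many semialgebraic families.
Cut these semialgebraic manifolds into boundedly many connected analytic semialgebraic cells, compatibly with $\R_{>0}^n$.
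A block is covered by the closures of those cells which it meets in a set with nonempty interior.
On such a cell $\mathcal U$, we have $q\circ\log=b$ by analytic continuation.

Let $P$ be the smallest affine subspace of rational direction containing $\log\mathcal U$.
Among the $z_i$, choose a system of coordinates on $P$.
As functions on $\mathcal U$, these are $\Q$-linearly independent modulo constants.
By Ax's theorem \cite{Ax}, they and their exponentials generate a field of transcendence degree at least $\dim P+\dim\mathcal U$ over $\C$.
The exponentials contribute at most $\dim\mathcal U$, because $\mathcal U$ is semialgebraic.
So the chosen $z_i$ are algebraically independent on $\mathcal U$, and $q=b$ on all of $P$.
\end{proof}

\begin{thing}
Put $\cJ_t\ceq\{\lambda(\gamma):\gamma\text{ generic},\ \ell(\gamma)\leq2\alpha t\}$.
By Corollary \ref{cor:linear}(b) and Lemma \ref{lem:generic}, we have $\PP_t(\lambda(\gamma)\in\cJ_t)\to1$.
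We take the simple roots as coordinates on $\fa$.
By (\ref{thing:omega}), Lemma \ref{lem:count} then applies with $H=O(t)$ to the Jordan projections of elements of length at most $2\alpha t$.
\end{thing}

\begin{lem}\label{lem:few}
There is $C$ such that, for $t\geq2$:
\begin{enumerate}
\item
$\PP_t(\lambda(\gamma)=z)\leq Ce^{-\beta t}$ for all $z\neq0$;
\item
$\PP_t(\ell(\gamma)=L)\leq Ce^{-\beta t/2}$ for $0<L\leq2\alpha t$;
\item
an affine subspace $P\subseteq\fa$ of rational direction with $0\notin P$ contains at most $t^C$ points of $\cJ_t$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Choose a restricted root $\chi$ with $x\ceq e^{2\chi(z)}\neq1$.
If $\lambda(\gamma)=z$, then $x$ is an eigenvalue of $\gamma\otimes\gamma$.
The polynomial $\det(x-g\otimes g)$ does not vanish at the element $g=\theta$, which has finite order.
So Lemma \ref{lem:escape} applies on every component.

(b) A sphere contains no affine line.
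By Lemma \ref{lem:count}, the elements of length $L$ therefore have $O(e^{\beta t/2})$ Jordan projections.
Now use (a).

(c) Some $\chi\in\fa^*_\Q$ takes a constant value $b\neq0$ on $P$.
If $\gamma$ is generic and $\lambda(\gamma)\in P$, then $e^b$ is a nonzero element of $\Omega(\gamma)$.
By Lemma \ref{lem:irreducible}, all these $\Omega(\gamma)$ are equal to a single space $\Omega$ of bounded dimension.
The height is a norm on $\Omega$.
The exponentials of the coordinates of our points are positive real algebraic numbers of bounded degree, lying in a ball of radius $O(t)$ in $\Omega$.
By the theorems of Northcott and Kronecker, two distinct such numbers are at distance at least $c$, where $c$ depends only on the bound for the degree.
A packing argument finishes the proof.
\end{proof}

\subsection{Statement and proof}\label{subsec:B}

\begin{thm}\label{thm:main-2}
Let $M$ be a closed irreducible locally symmetric manifold of noncompact type and rank at least two, and let $N$ be a closed analytic manifold of nonpositive curvature with the same spectrum.
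Then $N$ is locally symmetric and irreducible, and the universal covers of $M$ and $N$ are isometric.
\end{thm}

\noindent
\emph{Proof.}
By Proposition \ref{prop:audible}, for every $t$ the length $\ell$ has the same law for $M$ as for $N$.
In particular, $M$ and $N$ have the same set of lengths.
The argument has three steps:
\begin{enumerate}
\item[1.] show that $N$ is locally symmetric and irreducible;
\item[2.] find generic elements of the two fundamental groups whose Jordan projections correspond under a rational isometry;
\item[3.] use their tori to identify the universal covers.
\end{enumerate}

\begin{proof}[Step 1]
By Lemma \ref{lem:euclid} and Theorem \ref{thm:main}, $N$ has higher rank and no Euclidean factor.
By (\ref{thing:structure}.b), it suffices to show that no finite cover of $N$ is a nontrivial product $N_1\times N_2$.

Suppose otherwise.
Let $\Theta_1,\Theta_2$ be the squared lengths in the two factors, under the measure $\PP_t$ of $N_1\times N_2$.
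They are independent.
By (\ref{thing:heat}.c), the law of $\Theta_1+\Theta_2$ is at most $C$ times the law of $\ell^2$ for $M$.
Thus $\Theta_1+\Theta_2$ lies in $\Sigma_t\ceq\{|z|^2:z\in\cJ_t\}$ with probability tending to $1$.
Also $\PP_t(\Theta_2=0)\to0$, because the universal cover of $N_2$ has infinite volume.
So for large $t$ there is $b>0$ such that
\[
\PP_t(\Theta_1+b\in\Sigma_t)\geq0.9.
\]

Every value $x$ of $\Theta_1$ is a squared length of $N$, hence of $M$.
If $x+b\in\Sigma_t$, we obtain a point $(z,z')\in\fa\times\fa$ on the quadric
\[
|z|^2-|z'|^2=b,
\]
where $z\in\cJ_t$, and $z'$ is the Jordan projection of an element of $\Gamma$ with $|z'|^2=x$.
By Lemma \ref{lem:count}, these points lie in $O(e^{\beta t/6})$ affine subspaces of rational direction contained in the quadric.
The first projection of such a subspace does not contain $0$, because $b>0$.
By Lemma \ref{lem:few}(c), there are $O(e^{\beta t/5})$ possibilities for $z$, hence for $x$.

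Thus $\Theta_1$ lies in a set of $O(e^{\beta t/5})$ values with probability at least $0.9$.
By symmetry, so does $\Theta_2$.
Hence $\Theta_1+\Theta_2$ lies in a subset of $\Sigma_t$ of size $O(e^{2\beta t/5})$ with probability at least $0.8-o(1)$.
This contradicts Lemma \ref{lem:few}(b).
\end{proof}

\noindent
We may now apply \S\S\ref{subsec:generic}--\ref{subsec:count} to $N=\Gamma'\backslash Y'$, whose objects we mark with primes.
We use the same field $F$ for both manifolds.
The situation is symmetric, so we assume $\dim T\geq\dim T'$.

\begin{proof}[Step 2]
We begin with an observation.
Suppose that $\gamma\in\Gamma^0$ is generic and that $\lambda(\gamma)$ lies in the open chamber.
After conjugation in $G$, the Lie algebra of $T_\gamma$ meets $\fg$ in a Cartan subalgebra containing $\fa$, hence a maximally split one.
Restriction to $\fa$ identifies $\mathrm X_\gamma^\sigma$ with $\fa^*_\Q$.
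On this subspace, the isomorphism $\mathrm X_\gamma\to\Omega(\gamma)$ of Lemma \ref{lem:irreducible} is $\chi\mapsto e^{\chi(\lambda(\gamma))}$.
In particular $\dim A(\gamma)=r$, and $\lambda(\gamma)$ lies in no proper rational linear subspace of $\fa$.

Fix a small $\epsilon>0$.
Couple $\gamma\sim\PP_t$ and $\gamma'\sim\PP_t'$ so that $\ell(\gamma)=\ell(\gamma')$.
With probability tending to $1$, both elements are generic and
\begin{equation}\label{eq:drift}
|\lambda(\gamma)/2t-\rho|<\epsilon,\qquad|\lambda(\gamma')/2t-\rho'|<\epsilon.
\end{equation}
In that case both Jordan projections lie in the open chambers.
By Lemma \ref{lem:count}, the pair $(\lambda(\gamma),\lambda(\gamma'))$ then lies in one of $O(e^{\beta t/2})$ affine subspaces $P\subseteq\fa\times\fa'$ of rational direction contained in $\{|z|^2=|z'|^2\}$.
By Lemma \ref{lem:few}(a) and (c), the subspaces whose first projection misses $0$ account for probability $O(t^Ce^{-\beta t/2})$.
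On the other hand, $\PP_t(\gamma\in\Gamma^0)\to[\Gamma:\Gamma^0]^{-1}$.

We may therefore fix generic $\gamma\in\Gamma^0$ and $\gamma'\in\Gamma'$ satisfying \eqref{eq:drift}, whose Jordan projections lie on a subspace $P$ with linear first projection.
By the observation, this projection is all of $\fa$.
The only point of the quadric with $z=0$ is the origin.
Hence $P$ is the graph of a rational linear isometric embedding $f\colon\fa\to\fa'$, and $f(\lambda(\gamma))=\lambda(\gamma')$.

Since $f$ is rational and injective, $A(\gamma)=A(\gamma')$.
By irreducibility, $\Omega(\gamma)=\Omega(\gamma')$.
This space has dimension $\dim T\geq\dim T'$, so $\gamma'\in\Gamma'^0$ by Lemma \ref{lem:irreducible}.
The observation now applies to $\gamma'$ as well, so $r=r'$ and $f$ is bijective.
\end{proof}

\begin{proof}[Step 3]
Let $\iota$ be the composite $\mathrm X_\gamma\cong\Omega(\gamma)=\Omega(\gamma')\cong\mathrm X_{\gamma'}$.
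It is $\Gal_\Q$-equivariant, and on $\sigma$-invariants it is $\chi\mapsto\chi\circ f^{-1}$.
The images of $\Gal_F$ on the two sides are the Weyl groups, so $\iota$ carries $W$ to $W'$.
It therefore carries reflections to reflections, and lines spanned by roots to lines spanned by roots.

The restricted roots are the nonzero vectors $(\chi+\sigma\chi)/2$ with $\chi$ a root.
So $f$ carries the root hyperplanes of $\fa$ onto those of $\fa'$.
Only finitely many isometries do this, and $|f(\rho)-\rho'|<2\epsilon$ by \eqref{eq:drift}.
If $\epsilon$ was chosen small enough, then
\begin{equation}\label{eq:rho}
f(\rho)=\rho'.
\end{equation}

The simple factors of $\fh_\R$ correspond to the $\sigma$-orbits of irreducible $W$-summands of $\mathrm X_\gamma$.
A factor is complex if its orbit has two elements, and noncompact if the span of the orbit has a nonzero $\sigma$-invariant.
Thus $\iota$ matches the simple factors of $\fg$ with those of $\fg'$, preserving real ranks and the property of being complex.
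We claim that matched factors are isomorphic.
On an irreducible summand, $\iota$ carries the root system to a multiple of the other root system or of its dual.
We use the classification of real forms \cite[Chapter X]{He}.

In the first case, complex factors have the same type.
Real factors have the same root system with the same action of $\sigma$, computed on maximally split Cartan subalgebras.
So they have the same Satake diagram, and are isomorphic.

In the second case, we may assume that the root systems are not simply laced.
The types $\mathrm B_2$, $\mathrm G_2$ and $\mathrm F_4$ are self-dual, and their real forms are determined by the real rank.
It remains to exclude that $\mathrm B_n$ is matched with $\mathrm C_n$ for some $n\geq3$.
In standard coordinates, $\iota$ would be a multiple of a signed permutation.
For $\mathfrak{so}(p,q)$, the involution $\sigma$ preserves each coordinate line.
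For a noncompact $\mathfrak{sp}(p,q)$, it exchanges two of them.
So the two factors would be both split or both complex.
The corresponding components of $\rho$ and $\rho'$ would then be proportional to
\[
(2n-1,2n-3,\dots,1)\qquad\text{and}\qquad(n,n-1,\dots,1).
\]
No signed permutation makes these vectors proportional, contrary to \eqref{eq:rho}.
This proves the claim.

Matched irreducible factors of $Y$ and $Y'$ are therefore homothetic.
By \eqref{eq:rho}, their components of $\rho$ and $\rho'$ have the same length, so the factors are isometric.
Hence $Y$ and $Y'$ are isometric.
\end{proof}

\end{document}
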